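\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Xint#1{\mathchoice
{\XXint\displaystyle\textstyle{#1}}
{\XXint\textstyle\scriptstyle{#1}}
{\XXint\scriptstyle\scriptscriptstyle{#1}}
{\XXint\scriptscriptstyle\scriptscriptstyle{#1}}
\!\int}
\def\XXint#1#2#3{{\setbox0=\hbox{$#1{#2#3}{\int}$}
\vcenter{\hbox{$#2#3$}}\kern-.5\wd0}}
\def\dashint{\Xint-}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dd}{\, \mathrm{d}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\BV}{BV}

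\title[Variation of the maximal function]{Poincar\'e inequalities and the variation of the maximal function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hardy-Littlewood maximal operator, centred or non-centred and defined by an arbitrary convex body in $\R^n$, increases the variation of a function by at most a constant factor. In particular, this answers the endpoint question of Haj\l{}asz and Onninen for centred cubes and for non-centred balls. The local form of the estimate strengthens a theorem of Saari, and it shows that a Poincar\'e inequality of order one with a finite measure passes to the maximal function. We show that this fails for every order strictly between zero and one.
\end{abstract}

\subjclass[2020]{Primary: 42B25, 46E35, 26B30}
\keywords{Maximal function, Poincar\'e inequality, bounded variation, convex body}

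\maketitle

\section{Introduction}
The regularity theory of the Hardy-Littlewood maximal operator $M$ starts with Kinnunen's theorem \cite{Kinnunen} that $M$ is bounded on $W^{1,p}(\R^n)$ for $p>1$. Haj\l{}asz and Onninen \cite[Question 1]{HO} asked whether the endpoint estimate
\begin{equation}
\label{eq:HO}
\|\nabla Mu\|_{L^1(\R^n)} \leq C \|\nabla u\|_{L^1(\R^n)}
\end{equation}
holds, although $M$ is not bounded on $L^1(\R^n)$.

Saari \cite{Saari} approached such questions through Poincar\'e inequalities. Let $0<\alpha\leq 1$, let $\mu$ be a locally finite measure, and suppose that $u\geq 0$ satisfies
\begin{equation}
\label{eq:P}
\dashint_Q |u-u_Q| \dd x \leq \diam(Q)^{\alpha} \frac{\mu(Q)}{|Q|}
\end{equation}
for all cubes $Q$. His main theorem says that if the centred or non-centred maximal function over cubes is locally integrable, then
\begin{equation}
\label{eq:Saari}
\dashint_Q |Mu-(Mu)_Q| \dd x \leq C \diam(Q)^{\alpha} \inf_{z\in Q} M\mu(z).
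\end{equation}
Since $M\mu$ need not be locally integrable, \eqref{eq:Saari} does not provide a locally finite measure with which $Mu$ satisfies \eqref{eq:P}. This is why it stops short of \eqref{eq:HO}.

We determine for which $\alpha$ such a measure always exists. For $\alpha=1$ we prove that the mean oscillation in \eqref{eq:Saari} can be replaced by the variation:
\begin{equation}
\label{eq:intro}
\frac{|DMu|(Q)}{|Q|} \leq C \inf_{z\in Q} M\mu(z), \qquad |DMu|(\R^n)\leq C\mu(\R^n).
\end{equation}
Here $M$ is centred or non-centred, and cubes may be replaced by the homothetic copies of any convex body. The precise statement is Theorem \ref{thm:main}. It implies \eqref{eq:HO} for all these operators, and we also obtain the continuity of $u\mapsto\nabla Mu$ from $W^{1,1}(\R^n)$ to $L^1(\R^n)$. For each $\alpha\in(0,1)$, on the other hand, there is a function that satisfies \eqref{eq:P} with a finite measure while its maximal function satisfies \eqref{eq:P} with no locally finite measure. This is Theorem \ref{thm:counter}.

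Several cases of \eqref{eq:HO} are known. In dimension one it is due to Tanaka \cite{Tanaka} and to Aldaz and P\'erez L\'azaro \cite{AP} for the non-centred operator, and to Kurka \cite{Kurka} for the centred one. In higher dimensions, Weigt \cite{WeigtCubes} bounded the variation of the non-centred maximal function over cubes. His proof uses a tiling property that balls do not have. For non-centred balls there are results for radial functions by Luiro \cite{LuiroRadial} and for characteristic functions by Weigt \cite{WeigtChar}. The centred problem was recently solved for discs in the plane by OpenAI \cite{OpenAI}. Long \cite{Long} extended that proof to all dimensions and to convex bodies with $C^{1,\theta}$ boundary, as well as to certain other $C^1$ bodies. His constants depend on the regularity of the boundary, and he leaves general $C^1$ bodies and non-smooth bodies open. Our constants depend only on the dimension and on the ratio of the outer and inner radii of the body. To our knowledge, \eqref{eq:HO} is new both for centred cubes and for non-centred balls in every dimension $n\geq2$. We do not treat the general convolution kernels considered in \cite{CW}.

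The proof measures, at every location and scale, how far $\nabla u$ is from having a constant direction. These errors are summable. Up to them, we show that along suitable lines $Mu$ crosses a level no more often than $u$ does. This count is a one-dimensional analogue of Weigt's treatment of sets of high density \cite{WeigtChar,WeigtCubes}. Three features of our argument already appear in \cite{OpenAI}: the reduction to an estimate for signed averages, a telescoping measure of cancellation in which finer scales are discounted by a power, and a bound for the negative part of a directional derivative on one dyadic range of radii, based on concentration in thin shells. The idea of measuring this concentration in the values of the gradient of the gauge is Long's \cite{Long}. The count along lines replaces the direction histories of those two papers, and it also applies to non-centred operators. Lemma \ref{lem:difference} is what removes the smoothness of the body. No result of these papers is needed in the proofs.

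Section 2 fixes the notation and defines the error terms. The main theorem is stated and proved in Section 3. Its consequences for $\BV$ and $W^{1,1}$ are in Section 4, and the counterexample is in Section 5.

\section{Notation and preliminaries}
We work in $\R^n$ with $n\geq2$. We write $B_R=B(0,R)$, $t^{\pm}=\max(\pm t,0)$ and $u_E=\dashint_E u\dd x$. Cubes have sides parallel to the axes, and $c(Q)$ and $\ell(Q)$ are the centre and the side length of $Q$. Dyadic cubes are half-open and all other cubes are open.

Let $K$ be a compact convex set with the origin in its interior. Dilating $K$ does not change the operator $M$ below, so we assume that
\[ B_{c_0}\subset K\subset B_1 . \]
Unless indicated otherwise, $C$ and the constants implicit in $\lesssim$ depend only on $n$ and $c_0$. We call $K(x,r)=x+rK$ a \emph{body} of radius $r$, and we put
\[ A_rf(x)=\dashint_K f(x+rz)\dd z . \]
Let $Z=\{0\}$ in the centred case and $Z=K$ in the non-centred case. Define
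\[ Mu(x)=\sup_{r>0,\ z\in Z}A_r|u|(x-rz),\qquad M_Tf(x)=\sup_{0<r\leq T,\ z\in Z}A_rf(x-rz). \]
There is no absolute value in the definition of $M_T$. The maximal function $M\mu$ of a measure is defined in the same way as $Mu$. Up to constants, it does not depend on the choice of $K$ and $Z$.

We use standard properties of functions of bounded variation, for which we refer to \cite{AFP}. The Poincar\'e and trace inequalities hold in $K$ with constants depending only on $n$ and $c_0$, because a radial bi-Lipschitz map takes $K$ to a ball. The $\delta$-neighbourhood of the boundary of a convex subset of the unit ball has measure $\lesssim\delta$ for $\delta\leq1$. For a Lipschitz function $\phi$ on an interval and a Borel subset $E$, the area formula reads
\begin{equation}
\label{eq:area}
\int_E|\phi'|\dd s=\int_{\R}\#\bigl(E\cap\phi^{-1}(\lambda)\bigr)\dd\lambda .
\end{equation}

\begin{definition}
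Let $u\in L^1_{loc}(\R^n)$ and let $\mu$ be a locally finite positive Borel measure. The pair $(u,\mu)$ satisfies the \emph{Poincar\'e inequality of order $\alpha$} if \eqref{eq:P} holds for every cube $Q$.
\end{definition}

If $u\in\BV_{loc}(\R^n)$, then $(u,C|Du|)$ satisfies the inequality of order one. Conversely, that inequality for $(u,\mu)$ implies $u\in\BV_{loc}(\R^n)$ and $|Du|\lesssim\mu$; see \cite{Hajlasz,Miranda}. Indeed, the gradient at $x$ of a mollification of $u$ at scale $\delta$ is bounded by $C\delta^{-n}\mu(B(x,C\delta))$.

For a unit vector $e$ and $p\in\R^n$, let
\[ \epsilon_e(p)=|p|-e\cdot p\geq0 . \]
This is the integrand of the excess from the regularity theory of minimal surfaces. We have
\begin{equation}
\label{eq:tilt}
\bigl|p-|p|e\bigr|^2=2|p|\,\epsilon_e(p).
\end{equation}
Suppose that $h\cdot e\geq\sigma|h|$ with $\sigma>0$. Then \eqref{eq:tilt} and Young's inequality give
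\begin{equation}
\label{eq:cone}
h\cdot p\geq|h|\Bigl(\frac{\sigma}{2}|p|-\frac1\sigma\epsilon_e(p)\Bigr).
\end{equation}
Integrating along segments, we get for smooth $g$ and any ball $B(x,R)$
\begin{equation}
\label{eq:segment}
\int_{B(x,R)}\bigl(g(y)-g(y+h)\bigr)^+\dd y\leq\frac{|h|}{\sigma}\int_{B(x,R+|h|)}\epsilon_e(\nabla g)\dd y .
\end{equation}

Fix a real valued $f\in C_c^\infty(\R^n)$. Let $\psi_t=1_{B_t}/|B_t|$ and
\[ f_t=f*\psi_{t/2}*\psi_{t/4}*\psi_{t/8}*\cdots . \]
The infinite convolution of the kernels is a probability measure supported in $\overline{B_t}$. Hence $f_t\in C_c^\infty(\R^n)$, and $f_t\to f$ uniformly as $t\to0$. We use this mollification because $f_{2t}=\psi_t*f_t$.

Let $\theta\in(0,1)$ and let $L\geq\sqrt n$ be a power of two. Both will be fixed in Section 3 in terms of $n$ and $c_0$. For a dyadic cube $Q$ of side length $\ell$, define
\[ \E_j(Q,e)=\int_{B(c(Q),L\ell)}\epsilon_e(\nabla f_{2^{-j}\ell})\dd y,\qquad
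\E(Q)=\min_{|e|=1}\sum_{j=0}^\infty2^{-\theta j}\E_j(Q,e). \]

\begin{lemma}
\label{lem:packing}
For every $S\in2^{\mathbb Z}$,
\[ \sum_{\ell(Q)\geq S}\E(Q)\lesssim_{L}\sum_{j=0}^\infty(j+1)2^{-\theta j}\|\nabla f_{2^{-j}S}\|_{L^1}. \]
In particular, $\sum_Q\E(Q)\lesssim_{L,\theta}\|\nabla f\|_{L^1}$, where the sum is over all dyadic cubes.
\end{lemma}

\begin{proof}
The quantity $I(t)=\|\nabla f_t\|_{L^1}$ satisfies $I(2t)\leq I(t)\leq\|\nabla f\|_{L^1}$. Fix a dyadic length $\ell$ and put $s=4L\ell$. For $t=2^{-j}\ell$ we have $f_{2s}=k_j*f_t$, where $k_j=\psi_s*\psi_{s/2}*\cdots*\psi_t$. Here $\psi_s*\psi_{s/2}\gtrsim s^{-n}$ in $B_s$, and the other factors form a probability density supported in $B_{s/2}$. Thus $k_j\gtrsim s^{-n}$ in $B_{s/2}$, uniformly in $j$.

Let $\ell(Q)=\ell$ and $x\in Q$. Choose a unit vector $e$ such that $e\cdot\nabla f_{2s}(x)=|\nabla f_{2s}(x)|$. It does not depend on $j$, and
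\[ \ell^{-n}\E_j(Q,e)\lesssim_L k_j*\epsilon_e(\nabla f_t)(x)=k_j*|\nabla f_t|(x)-|\nabla f_{2s}(x)| . \]
We sum in $j$, integrate over $x\in Q$ and sum over the cubes to obtain
\[ \sum_{\ell(Q)=\ell}\E(Q)\lesssim_L\sum_{j=0}^\infty2^{-\theta j}\bigl(I(2^{-j}\ell)-I(8L\ell)\bigr). \]
For fixed $j$, the sum of these differences over dyadic $\ell\geq S$ telescopes. It is at most $(j+\log_2(8L))I(2^{-j}S)$.
\end{proof}

The next lemma says that, up to an error $\E(Q)$, the function $f$ increases in all directions that make an acute angle with $e$.

\begin{lemma}
\label{lem:monotone}
Let $Q$ be the unit cube centred at the origin, and let $e$ attain the minimum in the definition of $\E(Q)$. Write $\E=\E(Q)$ and $\E_j=\E_j(Q,e)$. Let $1\leq R\leq L/20$ and $0<\sigma\leq1$.
\begin{enumerate}
\item[(i)] If $|\xi|=1$, $\xi\cdot e\geq1/2$ and $t=2^{-j}$ with $j\geq1$, then
\[ \int_{B_R}\Bigl[\bigl(f_t(y)-f_{2t}(y+4t\xi)\bigr)^++\bigl(f_{2t}(y-4t\xi)-f_t(y)\bigr)^+\Bigr]\dd y\lesssim t\E_j . \]
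\item[(ii)] If $|h|\leq R$ and $h\cdot e\geq\sigma$, then
\[ \int_{B_R}\bigl(f(y)-f(y+h)\bigr)^+\dd y\lesssim_{R,\sigma}\E . \]
\item[(iii)] Let $P\subset B_R$ be a body with radius in $[1,2]$. If $f_{P+h}\leq f_P$ for some $h$ as in {\rm(ii)}, then
\[ \int_P|f-f_P|\dd y\lesssim_{R,\sigma}\E . \]
\end{enumerate}
\end{lemma}

\begin{proof}
We apply each part on a somewhat larger ball when proving the next one. All the balls involved stay inside $B_L$.

(i) The value $f_{2t}(y\pm4t\xi)$ is the mean of $f_t(y\pm h)$ over $h\in B(4t\xi,t)$. Such $h$ satisfy $|h|\leq5t$ and $h\cdot e\geq t$, so \eqref{eq:segment} applies.

(ii) Choose a dyadic number $s\in(\sigma/32,\sigma/16]$. We use (i) with $\xi=e$ to compare $f_t(y\pm4te)$ with $f_{2t}(y\pm8te)$, and we sum over dyadic $t\leq s/2$. This gives
\[ \int_{B_{2R}}\Bigl[\bigl(f(y)-f_s(y+4se)\bigr)^++\bigl(f_s(y-4se)-f(y)\bigr)^+\Bigr]\dd y\lesssim\E . \]
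Since $(h-8se)\cdot e\geq\sigma/2$, the remaining difference $f_s(y+4se)-f_s(y+h-4se)$ is controlled by \eqref{eq:segment}.

(iii) The hypothesis and (ii) imply $\int_P|f(y+h)-f(y)|\dd y\lesssim_{R,\sigma}\E$. For $k\in B(h/2,\sigma/4)$, both $k\cdot e$ and $(h-k)\cdot e$ are at least $\sigma/4$, and
\begin{align*}
|f(y+k)-f(y)|&\leq\bigl(f(y)-f(y+k)\bigr)^++\bigl(f(y+k)-f(y+h)\bigr)^+\\
&\qquad+|f(y+h)-f(y)| .
\end{align*}
By (ii) again, $\int_P|f(y+k)-f(y)|\dd y\lesssim_{R,\sigma}\E$. Let $\chi$ be a standard bump of integral one supported in $B(h/2,\sigma/4)$, and put $g(y)=\int\chi(k)f(y+k)\dd k$. As
\[ \nabla g(y)=-\int\nabla\chi(k)\bigl(f(y+k)-f(y)\bigr)\dd k, \]
we have $\int_P(|g-f|+|\nabla g|)\dd y\lesssim_{R,\sigma}\E$. The Poincar\'e inequality for $g$ in $P$ completes the proof.
\end{proof}

\section{Poincar\'e inequality and variation of the maximal function}
For a measure $\mu$ and a cube $Q$, put
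\[ \mu^*(Q)=\sup_{Q'\supset Q}\frac{\mu(Q')}{|Q'|}. \]
Then $\mu^*(Q)\lesssim\inf_QM\mu$. If $M\mu$ is finite at one point, then $\mu^*(Q)$ is finite for every $Q$. Otherwise \eqref{eq:Saari} has no content.

\begin{theorem}
\label{thm:main}
Let $M$ be the centred or the non-centred maximal operator defined by a convex body $K$ with $B_{c_0}\subset K\subset B_1$. Let $(u,\mu)$ satisfy the Poincar\'e inequality of order one, and assume that neither $Mu$ nor $M\mu$ is identically infinite. Then $Mu\in\BV_{loc}(\R^n)$, and
\begin{equation}
\label{eq:main}
|DMu|(A)\lesssim\mu(6Q)+|A|\,\mu^*(Q)
\end{equation}
for every cube $Q$ and every Borel set $A\subset Q$. In particular, \eqref{eq:intro} holds, and $Mu$ satisfies the Poincar\'e inequality of order one with a measure $\nu$ such that
\[ M\nu\lesssim M\mu\quad\text{everywhere},\qquad \nu(\R^n)\lesssim\mu(\R^n). \]
The constants depend only on $n$ and $c_0$.
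\end{theorem}

Nearly all of the work goes into the following statement on smooth functions. The theorem is deduced from it in Section \ref{sec:final}.

\begin{proposition}
\label{prop:smooth}
For every real valued $f\in C_c^\infty(\R^n)$ and every $T>0$,
\[ \|\nabla M_Tf\|_{L^1(\R^n)}\lesssim\|\nabla f\|_{L^1(\R^n)} . \]
\end{proposition}

\subsection{Counting along lines}
By scaling we may assume that $T$ is a power of two. The function $U=M_Tf$ is Lipschitz, and $U\geq f$. A body that attains the supremum defining $U(x)$ is called \emph{optimal} for $x$. One exists whenever $U(x)>f(x)$. For a dyadic cube $Q$ with $\ell(Q)\leq T/2$, let $E_Q$ be the set of points of $Q$ at which $U$ is differentiable and which have an optimal body with radius in $[\ell(Q),2\ell(Q)]$. These sets cover almost all of $\{U>f\}$.

For a unit vector $\xi$, let $G_\xi$ be the set of points $x$ such that $U$ is differentiable at $x$, $\partial_\xi U(x)>0$, and for some $s\geq0$
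\begin{equation}
\label{eq:good}
U\geq U(x)\ \text{ on the segment }[x,x+s\xi],\qquad f(x+s\xi)\geq U(x).
\end{equation}
The pairs $(x,\xi)$ for which \eqref{eq:good} holds with some $s$ form a $\sigma$-compact set. Thus $\{(x,\xi):x\in G_\xi\}$ is a Borel set. The same reasoning applies to $E_Q$ and to the sets $E_\xi$ below.

\begin{lemma}
\label{lem:good}
For every unit vector $\xi$ and every $\lambda_0\in(-\infty,\infty]$,
\[ \int_{G_\xi\cap\{U\leq\lambda_0\}}\partial_\xi U\dd x\leq\int_{\{f\leq\lambda_0\}}|\nabla f|\dd x . \]
\end{lemma}

\begin{proof}
Fix a line parallel to $\xi$ and a level $\lambda$. Consider the points $x\in G_\xi$ on the line with $U(x)=\lambda$. Since $U<\lambda$ immediately before each of them, their segments in \eqref{eq:good} are pairwise disjoint. Each segment contains a point where $f=\lambda$, because $f(x)\leq\lambda\leq f(x+s\xi)$. The claim follows from \eqref{eq:area} and Fubini's theorem.
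\end{proof}

We will prove that every Borel set $E\subset E_Q$ satisfies
\begin{equation}
\label{eq:key}
\int_E|\nabla U|\dd x\lesssim\E(Q)+\int_{\mathbb S^{n-1}}\int_{E\cap G_\xi}\partial_\xi U\dd x\dd\xi .
\end{equation}
All the terms scale in the same way. We may therefore assume that $Q$ is the unit cube centred at the origin and that $T\geq2$. Let $e$, $\E$ and $\E_j$ be as in Lemma \ref{lem:monotone}.

We now fix some constants. Put $c=c_0/2$. Choose $\sigma_0\in(0,1/2]$ so small that the band $\{\xi\in\mathbb S^{n-1}:|\xi\cdot e|<\sigma_0\}$ has at most half the measure of a spherical cap $\{\xi\in\mathbb S^{n-1}:|\xi-\xi_0|\leq c/6\}$. Let
\[ R_0=\sqrt n+4,\qquad R_1=(2R_0+1)/\sigma_0,\qquad R_2=2R_0+R_1+1, \]
and fix $L\geq20(R_2+5)$. Every body of radius at most $2$ that meets $Q$ lies in $B_{R_0}$.

Let $\lambda^*$ be the supremum of $f_P$ over the bodies $P\subset B_{R_0}$ with radius in $[1,2]$. For a unit vector $\xi$ with $\xi\cdot e\geq\sigma_0$ and for $\bar x\in\xi^\perp\cap B_{R_0}$, consider the possibly empty interval of levels
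\[ \Delta_\xi(\bar x)=\Bigl\{\lambda:\max_{R_1\leq s\leq R_1+1}f(\bar x+s\xi)<\lambda\leq\lambda^*\Bigr\}. \]
Its length satisfies
\[ |\Delta_\xi(\bar x)|\lesssim\int_{R_1}^{R_1+1}\int_{B_{R_0}}\bigl(f(y)-f(\bar x+s\xi)\bigr)^+\dd y\dd s . \]
The vector $h=\bar x+s\xi-y$ has $|h|\leq R_2$ and $h\cdot e\geq1$. By Lemma \ref{lem:monotone}(ii),
\begin{equation}
\label{eq:far}
\int_{\xi^\perp\cap B_{R_0}}|\Delta_\xi(\bar x)|\dd\bar x\lesssim\E .
\end{equation}
These intervals enter through the following consequence of the definition of $G_\xi$. Let $x=\bar x+s\xi\in E_Q\setminus G_\xi$ and $\partial_\xi U(x)>0$. Then
\begin{equation}
\label{eq:escape}
U\geq U(x)\text{ on }[x,\bar x+(R_1+1)\xi]\quad\Longrightarrow\quad U(x)\in\Delta_\xi(\bar x).
\end{equation}

\subsection{Non-centred case}
Let $E_\xi$ be the set of $x\in E_Q$ with $\nabla U(x)\neq0$ that have an optimal body $P$, with radius in $[1,2]$, such that
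\begin{equation}
\label{eq:inward}
B(x+c\xi,c^2/6)\subset P .
\end{equation}
We have $U\geq f_P=U(x)$ in $P$, so that $\nabla U(x)\cdot(y-x)\geq0$ for all $y\in P$. Hence $\partial_\xi U(x)\geq(c/6)|\nabla U(x)|$ in $E_\xi$.

Any body $P\ni x$ with radius in $[1,2]$ contains a ball $B(q,c)$ with $c\leq|q-x|\leq3$. By convexity it contains $B(x+c\xi_0,c^2/3)$, where $\xi_0=(q-x)/|q-x|$. So \eqref{eq:inward} holds whenever $|\xi-\xi_0|\leq c/6$. By the choice of $\sigma_0$,
\[ |\nabla U(x)|\lesssim\int_{\{|\xi\cdot e|\geq\sigma_0\}}1_{E_\xi}(x)\,\partial_\xi U(x)\dd\xi,\qquad x\in E_Q . \]
Thus \eqref{eq:key} follows once we show that
\begin{equation}
\label{eq:noncentred}
\int_{E_\xi\setminus G_\xi}\partial_\xi U\dd x\lesssim\E\qquad\text{whenever }|\xi\cdot e|\geq\sigma_0 .
\end{equation}

Let $\Lambda$ be the set of the values $f_P$ of those bodies $P\subset B_{R_0}$, with radius in $[1,2]$, for which $f_{P+h}\leq f_P$ for some $h$ with $|h|\leq R_2$ and $h\cdot e\geq c\sigma_0$. There is a fixed family of at most $C$ balls of radius $c$ such that each of these bodies contains a member $B$ of the family. Lemma \ref{lem:monotone}(iii) gives $|f_P-f_B|\lesssim\E$. Consequently $|\Lambda|\lesssim\E$.

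Let $x=\bar x+s_0\xi\in E_\xi\setminus G_\xi$, let $P$ be as in \eqref{eq:inward}, and suppose that $U(x)=f_P\notin\Lambda$. Since $x\in P-c\xi$, we have $f_{P-c\xi}\leq f_P$. This excludes $\xi\cdot e\leq-\sigma_0$. Hence $\xi\cdot e\geq\sigma_0$, and
\[ U(x+s\xi)\geq f_{P+s\xi}>f_P=U(x),\qquad c\leq s\leq R_2 . \]
Also $U\geq U(x)$ on $[x,x+c\xi]\subset P$. By \eqref{eq:escape}, $U(x)\in\Delta_\xi(\bar x)$.

On the line $\bar x+\R\xi$, the values that $U$ takes in $E_\xi\setminus G_\xi$ therefore belong to $\Lambda$ if $\xi\cdot e\leq-\sigma_0$, and to $\Lambda\cup\Delta_\xi(\bar x)$ if $\xi\cdot e\geq\sigma_0$. Each value is taken there at most $C$ times. Indeed, if $x\in E_\xi$, then $U\geq U(x)$ on $[x,x+c\xi]$ and $U<U(x)$ immediately before $x$, so two such points with the same value are at least $c$ apart. Now \eqref{eq:area} and \eqref{eq:far} give \eqref{eq:noncentred}.

\subsection{Preparation for the centred case}
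A centred maximal function need not stay above the level $f_P$ in an optimal body $P$. As a substitute, we bound the negative part of its directional derivative. The first step is to compare the derivative with a difference quotient. It is essential that the quotient has coefficient one, and that the error term does not involve the full mass of the gradient.

\begin{lemma}
\label{lem:difference}
There is $\gamma=\gamma(n)\in(0,1)$ with the following property. Let $g\in C^\infty(\R^n)$ and $V=\max_{1\leq r\leq2}A_rg$. Let $e$ and $\xi$ be unit vectors with $\xi\cdot e\geq1/2$. Then, for $R\geq1$ and $0<\tau\leq1$,
\[ \int_{B_R}(\partial_\xi V)^-\dd x\leq\int_{B_R}\frac{(V(x-\tau\xi)-V(x))^+}{\tau}\dd x+C\tau^\gamma\int_{B_{R+4}}\epsilon_e(\nabla g)\dd y . \]
\end{lemma}

\begin{proof}
Put
\[ \Theta(x)=\Bigl((\partial_\xi V(x))^--\frac{(V(x-\tau\xi)-V(x))^+}{\tau}\Bigr)^+ . \]
By a covering of $B_R$, translation and homogeneity, it suffices to prove
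\[ \int_{B_{c_0/4}}\Theta\dd x\lesssim\tau^\gamma\qquad\text{when}\qquad\int_{B_4}\epsilon_e(\nabla g)\dd y\leq1 . \]
We rotate everything, including $K$, so that $e=e_1$, and we write $y=(y_1,y')$. By \eqref{eq:tilt}, the gradient in the variables $y'$ satisfies
\begin{equation}
\label{eq:horizontal}
|\nabla'g|^2\leq2|\nabla g|\,\epsilon_e(\nabla g).
\end{equation}
We also subtract a constant so that $g$ has mean zero in $B_{c_0/2}$.

Let $F(x,r)=A_rg(x)$ and $m(x,r)=A_r|\nabla g|(x)$. We only use pairs with $|x|\leq c_0/2$ and $1\leq r\leq2$, for which $B_{c_0/2}\subset K(x,r)\subset B_3$. By \eqref{eq:cone} and the Poincar\'e inequality,
\begin{equation}
\label{eq:gain}
\partial_\xi F(x,r)\geq\tfrac14m(x,r)-C,\qquad A_r|g|(x)\lesssim m(x,r).
\end{equation}
For $\kappa\in\R$ we write
\begin{equation}
\label{eq:Dkappa}
D_\kappa F(x,r)=\partial_\xi F-\kappa\,\partial_rF=\dashint_K(\xi-\kappa z)\cdot\nabla g(x+rz)\dd z .
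\end{equation}

Let $E$ be the set of $x\in B_{c_0/4}$ at which $V$ is differentiable and $\partial_\xi V(x)<0$. Let $r(x)$ be the least maximizing radius, which is a lower semicontinuous function of $x$. For $x\in E$ we have $\partial_\xi V(x)=\partial_\xi F(x,r(x))$, because $F(\cdot,r(x))$ touches $V$ from below at $x$. Hence
\begin{equation}
\label{eq:stationary}
D_\kappa F(x,r(x))=\partial_\xi V(x)\qquad\text{if }\kappa=0\text{ or }1<r(x)<2 .
\end{equation}
By \eqref{eq:gain},
\begin{equation}
\label{eq:bounded}
m(x,r(x))\lesssim1\quad\text{and}\quad\Theta(x)\lesssim1,\qquad x\in E,
\end{equation}
while $\Theta=0$ almost everywhere in $B_{c_0/4}\setminus E$. So we may assume that $E\neq\varnothing$ and that $\tau$ is small, and we may discard subsets of $E$ of measure $\lesssim\tau^\gamma$. Define $\rho$, $\beta$ and $\gamma$ by
\[ \rho=\tau^{1/(4n+8)},\qquad\beta=\rho^{1/(n+4)},\qquad\tau^\gamma=\beta^{1/4}. \]
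Then $\tau/\rho$ and $\rho/\beta$ are as small as we wish.

Let $[-h_-,h_+]$ be the projection of $K$ to the first coordinate axis, so that $c_0\leq h_\pm\leq1$. The extreme heights reached by the bodies $K(x,r(x))$, $x\in E$, are
\[ a=\inf_{x\in E}\bigl(x_1-h_-r(x)\bigr),\qquad b=\sup_{x\in E}\bigl(x_1+h_+r(x)\bigr). \]

\smallskip
\noindent\textit{Step 1: the mass between the extreme heights.}
For small $\delta>0$, let $\mu_\delta$ be the restriction of $|\nabla g|\dd y$ to the slab
\[ \Sigma_\delta=\{y\in B_3:a+\delta\leq y_1\leq b-\delta\}. \]
We claim that its total mass satisfies
\begin{equation}
\label{eq:slab}
\|\mu_\delta\|\lesssim\delta^{-n-2}.
\end{equation}

Let $s\in[a+\delta,b-\delta]$ and $\delta'=c_0\delta/12$. Some body $K(x,r(x))$ with $x\in E$ contains a ball $B(p,\delta')$ with $p_1=s$. For $s\leq0$, take a body containing a point $q$ with $q_1\leq a+\delta/2$, put $p=(s/q_1)q$, and use the convex hull of $q$ and $B_{c_0/2}$. The case $s>0$ is symmetric.

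Choose a smooth $\chi$ with $1_{B(p,\delta'/2)}\leq\chi\leq1_{B(p,\delta')}$ and $|\nabla\chi|\lesssim\delta^{-1}\chi^{1/2}$. For $h\perp e_1$ with $p+h\in B_3$, let
\[ J(h)=\int\chi(y-h)\,\partial_1g(y)\dd y . \]
Then $\int\chi(y-h)|\nabla g|\dd y\leq J(h)+1$, and $J(0)\lesssim1$ by \eqref{eq:bounded}. For $i\geq2$, two integrations by parts give
\[ \partial_iJ(h)=-\int\partial_1\chi(y-h)\,\partial_ig(y)\dd y . \]
By \eqref{eq:horizontal} and the Cauchy-Schwarz inequality, $|\nabla J|\lesssim\delta^{-1}(J+1)^{1/2}$. Thus $(J+2)^{1/2}$ is $C/\delta$-Lipschitz, and $J\lesssim\delta^{-2}$. We have shown that $|\nabla g|$ has integral $\lesssim\delta^{-2}$ over every ball of radius $\delta'/2$ centred in $\Sigma_\delta$. A covering by $C\delta^{-n}$ such balls proves \eqref{eq:slab}.

\smallskip
\noindent\textit{Step 2: bodies that stay away from the extreme heights.}
Let $E_0$ be the set of $x\in E$ with $K(x,r(x))\subset\Sigma_{2\rho}$. Let $N(z)=\inf\{r>0:z\in rK\}$ be the gauge of $K$. It is convex and $1/c_0$-Lipschitz. Let $w(z)$ be the right derivative of $s\mapsto N(z+s\xi)$ at $s=0$. Then $|w|\leq1/c_0$, and $w$ is homogeneous of degree zero and non-decreasing in the direction $\xi$.

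At almost every $z\in\partial K$ the outer normal $\mathbf n$ satisfies $\xi\cdot\mathbf n=w(z)\,z\cdot\mathbf n$. The divergence theorem and integration along the rays from the origin show that, for smooth $\phi$,
\[ \int_K\partial_\xi\phi\dd z=\int_{\partial K}w\phi\,(z\cdot\mathbf n)\dd\mathcal H^{n-1}=\int_Kw\,(z\cdot\nabla\phi+n\phi)\dd z . \]
With $\phi(z)=g(x+rz)$ this turns \eqref{eq:Dkappa} into
\begin{equation}
\label{eq:radial}
\begin{split}
D_\kappa F(x,r)&=\frac1{|K|r^{n+1}}\int_{K(x,r)}\bigl(w(y-x)-\kappa\bigr)(y-x)\cdot\nabla g(y)\dd y\\
&\qquad+\frac nr\dashint_Kw(z)g(x+rz)\dd z .
\end{split}
\end{equation}
By \eqref{eq:gain}, the gradient of the last term with respect to $(x,r)$ is at most $Cm(x,r)$.

For $x\in E_0$, consider the shell
\[ S_x=\{y:|N(y-x)-r(x)|\leq2\tau/c_0\}. \]
Put $\kappa=0$ if $\dist(r(x),\{1,2\})\leq\tau/c_0$ or $\mu_\rho(S_x)=0$. Otherwise let $\kappa$ be the mean of $w(\cdot-x)$ over $S_x$ with respect to $\mu_\rho$. For $0\leq s\leq\tau$, let $x_s=x-s\xi$ and $r_s=r(x)+\kappa s$. Then $r_s\in[1,2]$, the body $K(x_s,r_s)$ lies in $\Sigma_\rho$, and its symmetric difference with $K(x,r(x))$ lies in $S_x$. By \eqref{eq:stationary}, \eqref{eq:radial} and the monotonicity of $w$,
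\[ |D_\kappa F(x_s,r_s)-\partial_\xi V(x)|\lesssim\tau\|\mu_\rho\|+H_1(x)+H_2(x), \]
where
\begin{align*}
H_1(x)&=\int\bigl(w(y-x+\tau\xi)-w(y-x)\bigr)\dd\mu_\rho(y),\\
H_2(x)&=\int_{S_x}|w(y-x)-\kappa|\dd\mu_\rho(y).
\end{align*}
Since
\[ V(x-\tau\xi)-V(x)\geq F(x_\tau,r_\tau)-F(x,r(x))=-\int_0^\tau D_\kappa F(x_s,r_s)\dd s, \]
we obtain $\Theta\lesssim\tau\|\mu_\rho\|+H_1+H_2$ in $E_0$.

As $w$ is bounded, Fubini's theorem gives $\int_{B_1}H_1\dd x\lesssim\tau\|\mu_\rho\|$. For fixed $y$, the set of $x$ with $\dist(N(y-x),\{1,2\})\leq3\tau/c_0$ has measure $\lesssim\tau$. So the points with $\dist(r(x),\{1,2\})\leq\tau/c_0$ contribute $\lesssim\tau\|\mu_\rho\|$ to the integral of $H_2$. At the other points, the Cauchy-Schwarz inequality and the choice of $\kappa$ give
\[ H_2(x)^2\leq\int_{S_x}\int_{S_x}|w(y-x)-w(\tilde y-x)|^2\dd\mu_\rho(y)\dd\mu_\rho(\tilde y). \]
Fix $y$ and $\tilde y$, and let $\psi$ be the restriction of $x\mapsto N(y-x)-N(\tilde y-x)$ to a bounded segment parallel to $\xi$. If $y,\tilde y\in S_x$, then $|\psi(x)|\leq4\tau/c_0$. The integrand above equals $(\psi')^2$ almost everywhere on the segment. As $\psi$ is a difference of two convex Lipschitz functions, $\psi'$ has supremum norm and variation $\lesssim1$. Let $\bar\psi$ be the truncation of $\psi$ at the levels $\pm4\tau/c_0$. An integration by parts gives
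\[ \int_{\{|\psi|\leq4\tau/c_0\}}(\psi')^2=\int\bar\psi'\psi'\lesssim\tau . \]
Hence the integral of $H_2^2$ over these points is $\lesssim\tau\|\mu_\rho\|^2$. Together with \eqref{eq:slab}, this yields
\[ \int_{E_0}\Theta\dd x\lesssim\tau^{1/2}\rho^{-n-2}=\tau^{1/4}\leq\tau^\gamma . \]

\smallskip
\noindent\textit{Step 3: bodies that nearly reach an extreme height.}
Let $E_-$ be the set of $x\in E$ with $x_1-h_-r(x)<a+2\rho$. Here the radius is nearly an affine function:
\[ |r(x)-r_*(x)|\lesssim\rho,\qquad r_*(x)=(x_1-a)/h_- . \]
Therefore the points of $E_-$ with $\dist(r(x),\{1,2\})\leq\rho$ or with $x_1+h_+r(x)>b-2\beta$ have their first coordinate in one of three intervals of length $\lesssim\beta$. We discard them from $E_-$. Put
\[ \kappa=-\xi_1/h_-,\qquad X(z)=\xi-\kappa z,\qquad d(z)=z_1+h_- . \]
Then $|X_1(z)|\lesssim d(z)$ in $K$. We cut $K$ into the two convex pieces
\[ K^*=\{z\in K:d(z)\geq\beta\},\qquad\Gamma=\{z\in K:d(z)\leq\beta\}. \]
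Let $x\in E_-$ and $|\tilde x-x|+|\tilde r-r(x)|\leq3\tau/c_0$. By \eqref{eq:Dkappa},
\[ |K|\,D_\kappa F(\tilde x,\tilde r)=\Bigl(\int_{K^*}+\int_\Gamma\Bigr)X(z)\cdot\nabla g(\tilde x+\tilde rz)\dd z=I(\tilde x,\tilde r)+II(\tilde x,\tilde r). \]
For $y\in B_3$, the point $(y-\tilde x)/\tilde r$ is within $C\rho$ of
\[ z(x,y)=(y-x)/r_*(x). \]

The set $\tilde x+\tilde rK^*$ lies in $\Sigma_{\beta/2}$. Changing variables to $y=\tilde x+\tilde rz$, we find
\[ |I(\tilde x,\tilde r)-I(x,r(x))|\lesssim H_3(x), \]
where
\[ H_3(x)=\tau\|\mu_{\beta/2}\|+\mu_{\beta/2}\bigl(\{y:\dist(z(x,y),\partial K^*)\leq C\rho\}\bigr). \]
Fix $y\in\Sigma_{\beta/2}$. We have
\[ d(z(x,y))=h_-\frac{y_1-a}{x_1-a},\qquad z(x,y)'=\frac{y'-x'}{r_*(x)} . \]
So $x\mapsto z(x,y)$ is injective in $\{x_1>a\}$, and its Jacobian is $\gtrsim\beta$ in absolute value in $E_-$. The $C\rho$-neighbourhood of $\partial K^*$ has measure $\lesssim\rho$. By \eqref{eq:slab},
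\[ \int_{E_-}H_3\dd x\lesssim\frac\rho\beta\,\beta^{-n-2}=\beta . \]

To estimate $II$, write $\tilde g(z)=g(\tilde x+\tilde rz)$ and $m=m(\tilde x,\tilde r)$. We have no upper bound for $m$. By \eqref{eq:gain} and the trace inequality, $\int_{\partial(sK)}|\tilde g|\dd\mathcal H^{n-1}\lesssim m$ for $1/2\leq s\leq1$. Since $N\geq1-\beta/h_-$ in $\Gamma$, it follows that $\int_\Gamma|\tilde g|\dd z\lesssim\beta m$. Clearly also
\[ \int_\Gamma|X_1\partial_1\tilde g|\dd z\lesssim\beta m . \]
Let $\Omega\subset\R^{n-1}$ be the image of $\Gamma$ under $z\mapsto z'$. It is convex. Let $\zeta:\Omega\to[0,1]$ be a $\beta^{-1/2}$-Lipschitz function which vanishes within distance $\beta^{1/2}$ of $\partial\Omega$ and equals one beyond distance $2\beta^{1/2}$. Then
\[ \int_\Gamma\zeta X'\cdot\nabla'\tilde g\dd z=\int_{\partial\Gamma}\zeta\tilde g\,X'\cdot\mathbf n'\dd\mathcal H^{n-1}-\int_\Gamma\tilde g\,\operatorname{div}'(\zeta X')\dd z . \]
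The last integral is at most $C\beta^{1/2}m$ in absolute value. On $\partial\Gamma\setminus\partial K$ we have $\mathbf n'=0$. If $z\in\partial\Gamma$, $\zeta(z')>0$ and $\mathbf n'\neq0$, there is $\bar z\in\Gamma$ with $\bar z'=z'+\beta^{1/2}\mathbf n'/|\mathbf n'|$. By convexity,
\[ 0\geq\mathbf n\cdot(\bar z-z)\geq\beta^{1/2}|\mathbf n'|-\beta . \]
Thus $|\mathbf n'|\leq\beta^{1/2}$, and the boundary integral is also at most $C\beta^{1/2}m$ in absolute value. Finally, \eqref{eq:horizontal} gives
\[ \int_\Gamma(1-\zeta)|\nabla'\tilde g|\dd z\lesssim\bigl(mH_4(x)\bigr)^{1/2},\qquad H_4(x)=\int_{Y_x}\epsilon_e(\nabla g)\dd y, \]
where $Y_x=\{y\in B_3:\dist(z(x,y)',\partial\Omega)\leq3\beta^{1/2}\}$. Integrating first in $x'$, with $y$ and $x_1$ fixed, we see that $\int_{E_-}H_4\dd x\lesssim\beta^{1/2}$. Altogether,
\[ |II(\tilde x,\tilde r)|\lesssim\beta^{1/4}m(\tilde x,\tilde r)+\beta^{-1/4}H_4(x). \]

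We apply this both at $(\tilde x,\tilde r)$ and at $(x,r(x))$, where \eqref{eq:stationary} and \eqref{eq:bounded} hold. The result is
\begin{equation}
\label{eq:pinned}
|D_\kappa F(\tilde x,\tilde r)-\partial_\xi V(x)|\leq C_1\beta^{1/4}m(\tilde x,\tilde r)+H(x),
\end{equation}
where $H=C(\beta^{1/4}+H_3+\beta^{-1/4}H_4)$ satisfies $\int_{E_-}H\dd x\lesssim\beta^{1/4}$.

The term with $m$ is absorbed by moving the centre slightly more slowly. Let $\eta=4C_1\beta^{1/4}$, which is at most $1/2$ for small $\tau$. For $0\leq s\leq\tau/(1-\eta)$, put $x_s=x-(1-\eta)s\xi$ and $r_s=r(x)+\kappa s$. Then $r_s\in[1,2]$, and \eqref{eq:pinned} applies to $(x_s,r_s)$. Together with \eqref{eq:gain} it gives
\[ \frac{\mathrm d}{\mathrm ds}F(x_s,r_s)=(-D_\kappa F+\eta\,\partial_\xi F)(x_s,r_s)\geq-\partial_\xi V(x)-H(x)-C\eta . \]
The centre ends at $x-\tau\xi$. Integrating in $s$, we obtain $\Theta\leq H+C\eta$ in $E_-$, and hence $\int_{E_-}\Theta\dd x\lesssim\beta^{1/4}=\tau^\gamma$.

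The remaining points of $E$ satisfy $x_1+h_+r(x)>b-2\rho$. For them we repeat Step 3 with the roles of the two extreme heights interchanged, using
\[ r_*(x)=(b-x_1)/h_+,\qquad\kappa=\xi_1/h_+,\qquad d(z)=h_+-z_1 . \]
Again $|X_1|\lesssim d$, and now $d(z(x,y))=h_+(b-y_1)/(b-x_1)$. The estimates for $I$ and $II$ used only absolute values, so \eqref{eq:pinned} and the conclusion are unchanged.
\end{proof}

\subsection{Centred case}
We fix $\theta=\gamma/2$ and return to $f$, $e$ and $\E$. Let $v=\max_{1\leq r\leq2}A_rf$, and let $\xi$ be a unit vector with $\xi\cdot e\geq1/2$. We first show that
\begin{equation}
\label{eq:negative}
\int_{B_{R_2}}(\partial_\xi v)^-\dd x\lesssim\E .
\end{equation}
For $j\geq5$, put $V_j=\max_{1\leq r\leq2}A_rf_{2^{-j}}$ and
\[ \mathcal V_j=\int_{B_{s_j}}(\partial_\xi V_j)^-\dd x,\qquad s_j=R_2+\sum_{i>j}2^{-i/2}\leq R_2+1 . \]
By \eqref{eq:cone}, $\partial_\xi V_5\geq-C\E_5$ almost everywhere in $B_{R_2+1}$. Hence $\mathcal V_5\lesssim\E_5$.

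Let $j\geq6$, $t=2^{-j}$ and $\tau=2^{-j/2}$, so that $\tau\geq8t$. Averaging Lemma \ref{lem:monotone}(i) over bodies, we get
\[ V_{j-1}(x-4t\xi)-Ct\E_j\leq V_j(x)\leq V_{j-1}(x+4t\xi)+Ct\E_j \]
in $B_{R_2+2}$. Therefore, for almost every $x\in B_{s_j}$,
\begin{align*}
V_j(x-\tau\xi)-V_j(x)&\leq V_{j-1}(x-(\tau-4t)\xi)-V_{j-1}(x-4t\xi)+Ct\E_j\\
&\leq\int_0^\tau(\partial_\xi V_{j-1})^-(x-s\xi)\dd s+Ct\E_j .
\end{align*}
Lemma \ref{lem:difference} with $g=f_t$ now gives
\[ \mathcal V_j\leq\mathcal V_{j-1}+C(t/\tau+\tau^\gamma)\E_j\leq\mathcal V_{j-1}+C2^{-\theta j}\E_j . \]
Thus $\sup_j\mathcal V_j\lesssim\E$. Since $V_j\to v$ uniformly, \eqref{eq:negative} follows by lower semicontinuity.

We have $v\leq U$, with equality in $E_Q$. Hence $\nabla v=\nabla U$ almost everywhere in $E_Q$. Fix $\bar x\in\xi^\perp\cap B_{R_0}$, and let $\phi(s)=v(\bar x+s\xi)$ for $-R_0\leq s\leq R_1+1$. By \eqref{eq:area}, for almost every $\lambda$ the set $\phi^{-1}(\lambda)$ is finite, and $\phi'$ exists and is non-zero at each of its points. Take $s\in\phi^{-1}(\lambda)$ with $\phi'(s)>0$ and $\bar x+s\xi\in E_Q\setminus G_\xi$. If $\phi^{-1}(\lambda)$ has a next point, then $\phi'<0$ there. If $s$ is its last point, then $U\geq v\geq\lambda$ on the rest of the segment, and $\lambda\in\Delta_\xi(\bar x)$ by \eqref{eq:escape}. So \eqref{eq:area} gives
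\[ \int_{\{s\,:\,\bar x+s\xi\in E_Q\setminus G_\xi\}}(\phi')^+\dd s\leq\int_{-R_0}^{R_1+1}(\phi')^-\dd s+|\Delta_\xi(\bar x)| . \]
We integrate in $\bar x$ and use \eqref{eq:far} and \eqref{eq:negative} to obtain
\[ \int_{E_Q\setminus G_\xi}|\partial_\xi U|\dd x\lesssim\E . \]
Since $|p|\lesssim\int_{\{\xi\cdot e\geq1/2\}}|\xi\cdot p|\dd\xi$ for all $p\in\R^n$, this proves \eqref{eq:key} in the centred case.

\subsection{Final estimate}
\label{sec:final}
From here on the two cases are treated together.

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
We have $\nabla U=\nabla f$ almost everywhere in $\{U=f\}$. Almost all of $\{U>f\}$ is a disjoint union of Borel sets $E_Q'\subset E_Q$. Summing \eqref{eq:key} over them, we get
\[ \int_{\{U>f\}}|\nabla U|\dd x\lesssim\sum_Q\E(Q)+\int_{\mathbb S^{n-1}}\int_{G_\xi}\partial_\xi U\dd x\dd\xi . \]
By Lemmas \ref{lem:packing} and \ref{lem:good}, the right side is $\lesssim\|\nabla f\|_{L^1}$.
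\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We know that $u\in\BV_{loc}(\R^n)$ and $|D|u||\leq|Du|\lesssim\mu$, so we may assume that $u\geq0$. Fix a cube $Q$. Following \cite{Saari}, we write $Mu=\max(U_1,U_2)$, where $U_1=M_{\ell(Q)}u$ and $U_2$ is the supremum over the radii $r>\ell(Q)$.

The function $x\mapsto A_ru(x-rz)$ is continuous, and its weak gradient is $Du(K(x-rz,r))/|rK|$. For $r>\ell(Q)$ and $z\in Z$, these gradients are bounded by $C\mu^*(Q)$ in $Q$. They are also uniformly bounded in every larger cube. As $Mu$ is finite somewhere, $U_2$ is finite everywhere, and it is $C\mu^*(Q)$-Lipschitz in $Q$.

Take $\chi\in C_c^\infty(6Q)$ with $0\leq\chi\leq1$, $\chi=1$ in $5Q$ and $|\nabla\chi|\lesssim1/\ell(Q)$. Put $f=\chi(u-u_{6Q})$. Then $U_1=u_{6Q}+M_{\ell(Q)}f$ in $Q$, and $|Df|(\R^n)\lesssim\mu(6Q)$ by the Poincar\'e inequality. The standard mollifications $f^\delta$ converge to $f$ in $L^{n/(n-1)}(\R^n)$, and
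\[ |M_{\ell(Q)}f^\delta-M_{\ell(Q)}f|\leq M(f^\delta-f)\to0 \]
in the same space. By Proposition \ref{prop:smooth} and the lower semicontinuity of the variation, $U_1\in\BV(Q)$ and $|DU_1|(Q)\lesssim\mu(6Q)$.

Since $|DMu|\leq|DU_1|+|DU_2|$ in $Q$, we have proved \eqref{eq:main}. The choice $A=Q$ gives $|DMu|(Q)\lesssim|Q|\mu^*(Q)$. The right side is at most $\mu(\R^n)$ and at most $C|Q|\inf_QM\mu$. This is \eqref{eq:intro}, and we can take $\nu=C|DMu|$.
\end{proof}

\section{The endpoint spaces}
In this section $M$ is any of the operators in Theorem \ref{thm:main}. For centred operators defined by $C^{1,\theta}$ bodies, the corresponding results are in \cite{Long}. The removal of the singular part $D^s$ in the next proof follows \cite{OpenAI}.

\begin{corollary}
\label{cor:HO}
Let $u\in\BV_{loc}(\R^n)$ with $|Du|(\R^n)<\infty$. Then
\[ |DMu|(\R^n)\lesssim|Du|(\R^n)\qquad\text{and}\qquad|D^sMu|\lesssim|D^su| . \]
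If $u\in W^{1,1}(\R^n)$, then $Mu\in W^{1,1}_{loc}(\R^n)$ and \eqref{eq:HO} holds. Moreover, for all $\lambda>0$,
\begin{equation}
\label{eq:tail}
\int_{\{|\nabla Mu|>C\lambda\}}|\nabla Mu|\dd x\lesssim\int_{\{|\nabla u|>\lambda\}}|\nabla u|\dd x .
\end{equation}
\end{corollary}

\begin{proof}
By the Sobolev inequality, $u$ differs from a constant by a function in $L^{n/(n-1)}(\R^n)$. So $Mu$ is finite almost everywhere, and Theorem \ref{thm:main} applies with $\mu=C|Du|$. This gives the first bound.

Let $A$ be a compact null set. Cover it by cubes $Q_i$ of side length $\delta$ that meet $A$ and for which the cubes $6Q_i$ have bounded overlap. By \eqref{eq:main},
\[ |DMu|(A)\lesssim|Du|(A+B_{C\delta})\to|Du|(A)\qquad\text{as }\delta\to0 . \]
Inner regularity gives the second bound, and \eqref{eq:HO} follows.

Let $Q_i$ now be the maximal dyadic cubes in which the mean of $|\nabla Mu|$ exceeds $C\lambda$. If $C$ is large enough, \eqref{eq:intro} shows that $M|\nabla u|>2\lambda$ in their interiors. The left side of \eqref{eq:tail} is therefore $\lesssim\lambda|\{M|\nabla u|>2\lambda\}|$. We conclude by the weak type estimate for $M$, applied to $|\nabla u|1_{\{|\nabla u|>\lambda\}}$.
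\end{proof}

The map $u\mapsto\nabla Mu$ is not sublinear, so its continuity needs a separate argument. In dimension one it was proved in \cite{CMP,GR}. The pointwise convergence below follows an idea of Luiro \cite{Luiro}.

\begin{corollary}
If $u_i\to u$ in $W^{1,1}(\R^n)$, then $\nabla Mu_i\to\nabla Mu$ in $L^1(\R^n)$.
\end{corollary}

\begin{proof}
Since $|u_i|\to|u|$ in $W^{1,1}(\R^n)$, we may assume that all the functions are non-negative. By a diagonal argument it is enough to consider $u_i\in C_c^\infty(\R^n)$. By \eqref{eq:HO} we may assume that $u\neq0$, and then that $u_i\neq0$. The gradients $\nabla Mu_i$ are uniformly integrable by \eqref{eq:tail}. In view of Vitali's convergence theorem, it remains to prove that every subsequence has a further subsequence converging to $\nabla Mu$ almost everywhere, and that no mass escapes to infinity.

Pass to a subsequence along which $M(u_i-u)$ and $M|\nabla u_i-\nabla u|$ tend to zero almost everywhere. For almost every $x$, the maps
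\[ (r,z)\mapsto A_ru(x-rz),\qquad(r,z)\mapsto A_r\nabla u(x-rz) \]
extend continuously to the compact space $[0,\infty]\times Z$, and they are the uniform limits of the corresponding maps for $u_i$. For almost every $x$, the second map equals $\nabla Mu(x)$ at every maximum point of the first. For $0<r<\infty$ this holds because the $C^1$ function $A_ru(\cdot-rz)$ touches $Mu$ from below at a point of approximate differentiability. For $r=0$ it holds because $\nabla Mu=\nabla u$ almost everywhere in $\{Mu=u\}$. There are no maximum points with $r=\infty$. The same statements hold for each $u_i$. Maximum points for $u_i$ accumulate only at maximum points for $u$, so $\nabla Mu_i(x)\to\nabla Mu(x)$.

Next let $S<T$ be powers of two, let $f=u_i$, and put $\lambda_0=\sup_k\|u_k\|_{L^1}/|SK|$. In $\{M_Tf>M_Sf\}$ we have $M_Tf\leq\lambda_0$, and almost all of this set is covered by the sets $E_Q$ with $\ell(Q)\geq S$. In any bounded set, $M_Tf=Mf$ for large $T$. Hence \eqref{eq:key} and Lemmas \ref{lem:packing} and \ref{lem:good} give
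\[ \int_{\{Mf>M_Sf\}}|\nabla Mf|\dd x\lesssim\sum_{j=0}^\infty(j+1)2^{-\theta j}\|\nabla f_{2^{-j}S}\|_{L^1}+\int_{\{f\leq\lambda_0\}}|\nabla f|\dd x . \]
Since $\|\nabla f_t\|_{L^1}\lesssim\min(\|\nabla f\|_{L^1},\|f\|_{L^1}/t)$, the sum tends to zero as $S\to\infty$, uniformly in $i$. The upper limit of the last term as $i\to\infty$ is at most $\int_{\{u\leq2\lambda_0\}}|\nabla u|\dd x$, which also tends to zero as $S\to\infty$.

In the complementary set, $\nabla Mf=\nabla M_Sf$ almost everywhere. Apply Proposition \ref{prop:smooth} to $\chi f$, where $\chi$ is a cutoff that vanishes in $B_R$ and equals one outside $B_{R+1}$. We get
\[ \int_{\{|x|>R+1+2S\}}|\nabla M_Sf|\dd x\lesssim\int_{\{|x|>R\}}(f+|\nabla f|)\dd x . \]
For fixed $S$, this tends to zero as $R\to\infty$, uniformly in $i$.
\end{proof}

\section{Poincar\'e inequalities of fractional order}
We conclude by showing that Theorem \ref{thm:main} has no counterpart for $0<\alpha<1$. In this range the right side of \eqref{eq:Saari} cannot be replaced by the fractional average of a locally finite measure.

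\begin{theorem}
\label{thm:counter}
Let $0<\alpha<1$, and let $M$ be any of the operators in Theorem \ref{thm:main}. There are a compactly supported function $0\leq u\in L^2(\R^n)$ and a finite measure $\mu$ such that $(u,\mu)$ satisfies the Poincar\'e inequality of order $\alpha$, but $(Mu,\nu)$ does not satisfy it for any locally finite measure $\nu$.
\end{theorem}

\begin{proof}
Let $m\geq3$ be a large integer, define $q$ by $mq^{1-\alpha}=1$, and put $\delta=mq=q^\alpha$. Then $\delta\to0$ as $m\to\infty$, and we assume that $\delta\leq c_0/6$.

Start from the interval $[0,1]$, of generation zero. In each interval of generation $j-1$, place $m$ equally spaced closed intervals of length $q^j$, with the first and the last at its two ends. They form generation $j$, and those not at the ends are called \emph{inner}. The gaps between consecutive children are the gaps of generation $j$. Their length $g_j$ satisfies $q^j/(2\delta)\leq g_j\leq q^{j-1}$, and distinct intervals of generation $j$ are at least $g_j$ apart. Let $\mathcal C$ be the resulting Cantor set, and let $\omega$ be the probability measure that gives mass $m^{-j}=q^{j(1-\alpha)}$ to each interval of generation $j$. Then
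\begin{equation}
\label{eq:cantor}
\omega\bigl((p-d,p+d)\bigr)\gtrsim_md^{1-\alpha},\qquad p\in\mathcal C,\quad0<d\leq1 .
\end{equation}
Let $W_j$ be the union of the inner intervals of generation $j$, and let $\varphi=\sum_{j\geq1}1_{W_j}$. Since $|W_j|\leq\delta^j$, we have $\varphi\in L^2(\R)$. An interval $I$ with $|I|\geq g_k/3$ meets at most $4|I|/g_k$ intervals of generation $k$. Hence
\begin{equation}
\label{eq:density}
|I\cap W_j|\leq8\delta^{j-k+1}|I|\qquad\text{if }|I|\geq g_k/3\text{ and }j\geq k\geq1 .
\end{equation}
Take a compactly supported Lipschitz function $\chi:\R^{n-1}\to[0,1]$ that equals one in $[-1,2]^{n-1}$, and set $u(x)=\varphi(x_1)\chi(x')$.

\smallskip
\noindent\textit{The inequality for $u$.}
We claim that every bounded open interval $I$ satisfies
\begin{equation}
\label{eq:phi}
\int_I|\varphi-\varphi_I|\dd s\lesssim_{m,\alpha}|I|^\alpha\omega(I).
\end{equation}
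If $I$ misses $\mathcal C$, then $\varphi$ is constant in $I$. Otherwise let
\[ d=\min\Bigl(1,\max_{p\in\mathcal C}\dist(p,\R\setminus I)\Bigr),\qquad o_j=\int_I|1_{W_j}-(1_{W_j})_I|\dd s . \]
We have $o_j\leq4d$. This is clear if $d=1$. If $d<1$, it holds because $1_{W_j}$ is constant on the points of $I$ at distance more than $d$ from its ends. Let $k\geq1$ be the least index with $g_k\leq|I|$. By \eqref{eq:density},
\[ o_j\lesssim\min(d,\delta^{j-k}|I|)\leq d^{1-\alpha}|I|^\alpha\delta^{\alpha(j-k)},\qquad j\geq k . \]
For $j<k$, at most one $o_j$ is non-zero. Indeed, the endpoints of the intervals of earlier generations are at distance at least $g_j>|I|$ from $W_j$. As $d\leq|I|$, summation gives $\sum_jo_j\lesssim_\alpha|I|^\alpha d^{1-\alpha}$, and \eqref{eq:cantor} yields \eqref{eq:phi}.

In a cube $Q=I\times Q'$ we have
\[ |u-\varphi_I\chi_{Q'}|\leq|\varphi-\varphi_I|\,\chi+\varphi_I\,|\chi-\chi_{Q'}| . \]
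Moreover,
\[ \int_{Q'}|\chi-\chi_{Q'}|\dd x'=2\int_{Q'}(\chi-\chi_{Q'})^+\dd x'\lesssim\min(\ell(Q),1)\,|Q'\cap\supp\chi| . \]
So \eqref{eq:P} holds with a multiple $\mu$ of the finite product measure $(\omega+\varphi\dd x_1)\times1_{\supp\chi}\dd x'$.

\smallskip
\noindent\textit{The oscillation of $Mu$.}
Let $G$ be a gap of generation $k$, and let $\lambda$ be the constant value of $\varphi$ in $G$. Take $x\in G\times(0,1)^{n-1}$.

Suppose first that $x_1$ is in the middle third of $G$. Exactly $\lambda$ of the sets $W_j$ contain $x_1$, and the others satisfy $\dist(x_1,W_j)\geq g_j/3$. Let $P$ be a body containing $x$, and let $I$ be its projection to the first axis. The mean of $y\mapsto1_{W_j}(y_1)$ over $P$ is $\lesssim|I\cap W_j|/|I|$. If $k'\geq1$ is the least index with $g_{k'}\leq3|I|$, then the sets $W_j$ that meet $I$ but do not contain $x_1$ have $j\geq k'$. Summing \eqref{eq:density}, we obtain
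\[ Mu(x)\leq\lambda+C_2\delta, \]
where $C_2$ depends only on $n$ and $c_0$.

The gap $G$ is adjacent to an inner interval $J$ of generation $k$. We have $\varphi\geq\lambda+1$ in $J$ and $\varphi\geq\lambda$ in the parent of $J$. Suppose next that $\dist(x_1,J)\leq q^k$, and let $P=K(x,2q^k/c_0)$. Since $3q^k/c_0\leq g_k\leq1$, the projection of $P$ to the first axis lies in the parent of $J$, and $\chi(y')=1$ for $y\in P$. As $P\supset B(x,2q^k)$, a fixed proportion of $P$ lies over $J$. Thus
\[ Mu(x)\geq\lambda+c_2, \]
where $c_2>0$ depends only on $n$ and $c_0$.

Fix $m$ so large that $C_2\delta\leq c_2/2$. From now on constants may depend on $m$ and $\alpha$, so that $g_k$ is comparable to $q^k$. The two bounds show that $\dashint_Q|Mu-(Mu)_Q|\dd x\gtrsim1$ for every cube $Q=G\times Q'$ with $Q'\subset(0,1)^{n-1}$. If $(Mu,\nu)$ satisfies the Poincar\'e inequality of order $\alpha$, then $\nu(Q)\gtrsim g_k^{n-\alpha}$ for these cubes. There are at least $m^{k-1}$ gaps of generation $k$, and each carries $\gtrsim g_k^{1-n}$ disjoint cubes. The gaps of all generations are pairwise disjoint, so
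\[ \nu([0,1]^n)\gtrsim\sum_{k=1}^\infty m^kq^{k(1-\alpha)}=\sum_{k=1}^\infty1=\infty . \qedhere \]
\end{proof}

\end{document}
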